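\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\title{Real points of osculating Schubert varieties\\ in $G^\mathbb C$-flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\m}{\medskip\noindent}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Wr}{\mathrm{Wr}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\bw}{\mathbf w}
\newcommand{\bt}{\mathbf t}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\maketitle

\begin{abstract}
The principal $SL_2$ of a split real group $G$ determines a family of
Borel subgroups parametrized by the projective line. B.~and M.~Shapiro
conjectured that a Schubert problem posed with respect to real members of
this family has only real solutions. This is true for Grassmannians and
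false in general. We prove that for a maximal parabolic subgroup $P$ the
conjecture holds in $G^\C/P$ if and only if $G^\C/P$ is minuscule. In
particular it holds, with transversality, in the Cayley plane and in the
Freudenthal variety. The main ingredient is a reality criterion valid in
every flag manifold. It also shows that for simply laced $G$ and arbitrary
$P$ every Levi-movable problem has only real solutions.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction and Notation}

Throughout, $G^\C$ is a simply connected simple complex group and $G$ is
the split real form given by Chevalley generators $e_j,h_j,f_j$, $j\in\Pi$.
The opposite Borel subgroups are $B=TN$ and $B^-=TN^-$. The simple roots,
fundamental weights and Weyl group are $\alpha_j$, $\omega_j$ and $W$.
Fix a non-empty subset $I\subset\Pi$, put $J=\Pi\setminus I$, and let
$P=LU\supset B$ be the parabolic subgroup whose Levi factor has simple roots
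$\alpha_j$, $j\in J$. Let $Z=G^\C/P$ and $d=\dim_\C Z$. The set $Z(\R)$ of
real points is the closed $G$-orbit in $Z$.

\m
Let $W^P$ be the set of shortest coset representatives. For $w\in W^P$
the cell $O^w=B^-wP/P$ has codimension $\ell(w)$, and its closure is denoted
by $X^w$. The complement of the open cell $O\cong\C^d$ is the union of the
divisors $Y_i=X^{s_i}$, $i\in I$.

\m
Write the sum of the positive coroots as $2\rho^\vee=\sum c_jh_j$, so that
$c_j=2\langle\omega_j,\rho^\vee\rangle$, and let $e=\sum e_j$ and
$f=\sum c_jf_j$. The triple $(e,2\rho^\vee,f)$ defines the principal
homomorphism $SL_2(\C)\to G^\C$, which is real. The $SL_2$-orbit of $B^-$
is the family of {\it osculating} Borel subgroups
$$
B_t=\exp(-te)B^-\exp(te),\quad t\in\C,\qquad B_\infty=B .
$$
Any two of them are opposite. We write $O^w(t)$, $X^w(t)$, $O(t)$ and
$Y_i(t)$ for the corresponding translates. For $\bw=(w_1,\dots,w_r)$ and a
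tuple $\bt$ of distinct points of $\PP^1$ let
$$
A(\bw,\bt)=X^{w_1}(t_1)\cap\dots\cap X^{w_r}(t_r).
$$
We call $\bw$ a {\it Schubert problem} if $\sum\ell(w_k)=d$. The Shapiro
conjecture for $Z$ is the following statement:
{\it For every Schubert problem and all distinct $t_k\in\PP^1(\R)$, the
intersection $A(\bw,\bt)$ is transversal and contained in $Z(\R)$.}

\m
For Grassmannians of $2$-planes this was proved by Eremenko and Gabrielov
(\cite{EG}), and for all Grassmannians by Mukhin, Tarasov and Varchenko
(\cite{MTV1}, \cite{MTV2}; see \cite{LP} and \cite{KP} for later
approaches). Purbhoo deduced it for the maximal orthogonal Grassmannians
(\cite{P}), and the quadrics are elementary. On the other hand, Sottile
found that it fails for Lagrangian Grassmannians (\cite{S1}), and it also
fails for certain manifolds of partial flags (\cite{RSSS}). A survey is
given in (\cite{S2}). This leaves the problem of determining the flag
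manifolds for which the conjecture is true. To our knowledge it has not
previously been decided for the minuscule manifolds of $E_6$ and $E_7$, and
no classification was known for maximal $P$.

\m
Let $v_j$ be a highest weight vector of weight $\omega_j$, and let
$\delta_j(g)$ be the coefficient of $v_j$ in $gv_j$. For $x=gP$ and $i\in I$
the {\it Wronskian}
$$
\Wr_{x,i}(t)=\delta_i(\exp(te)g)
$$
is well defined up to a constant factor. We regard it as a binary form of
degree $c_i$, so that it may vanish at $\infty$. Its zeros are the points
$t$ with $x\in Y_i(t)$. For a Grassmannian it is the usual Wronskian of a
space of polynomials. The following extension of the theorem of
(\cite{MTV1}) to all flag manifolds is proved in $\S\,\ref{reality}$.

\begin{thm}\label{criterion}
Let $G$ and $P$ be arbitrary and let $x\in Z$. If all zeros of the forms
$\Wr_{x,i}$, $i\in I$, lie in $\PP^1(\R)$, then $x\in Z(\R)$.
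\end{thm}

\m
Our main result solves the above problem for maximal $P$, i.e., for
$I=\{i\}$: {\it The Shapiro conjecture holds in $Z$ if and only if
$\omega_i$ is minuscule} (Thm.~\ref{main}). The affirmative part is proved
uniformly and includes $E_6/P_1$ and $E_7/P_7$. In every other case we
exhibit a problem with three real points whose two solutions are non-real.
For arbitrary $P$ and simply laced $G$ we also show that all problems which
are Levi-movable in the sense of Belkale and Kumar have only real solutions
(Cor.~\ref{movable}).

\m
Our counting principle also appears in the study of cycle spaces by
Huckleberry and Ntatin (\cite{HN}). There a cycle is tested against Schubert
varieties. A compact intersection inside an affine cell is finite and has
at most as many points as the intersection number. Once that number is
attained, the intersection is transversal and no further incidence can
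occur. We use this first for the rational curves $t\mapsto\exp(te)x$, whose
incidences with the divisors $Y_i$ are exhausted by the given Schubert
conditions. We use it again to pass transversality from one Schubert problem
to another. For Grassmannians the first count is due to Eisenbud and Harris
(\cite{EH}).

\m
The idea of deriving reality from the self-adjointness of the Gaudin model
is due to Mukhin, Tarasov and Varchenko (see \cite{LMV} for self-dual
spaces). We rely on the description of the Gaudin spectrum which was
completed by Rybnikov (\cite{R}), and we apply it to the Levi factor $L$.
The oper which we attach to a point of $Z$ is a parabolic version of the
Miura opers of (\cite{F}) and (\cite{MV}). Tensor invariants of $L$ have
been related to Schubert calculus in a different way in (\cite{BKR}).

\section{Basic incidence relations}\label{incidence}

The form $\Wr_{x,i}$ is the component of $gv_i$ in the irreducible
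$SL_2$-module generated by $v_i$. Thus it depends equivariantly on $x$, and
local statements on $\PP^1$ need only be checked at $t=0$. For $w\in W^P$
define
\begin{equation}\label{orders}
m_i(w)=\langle\omega_i-w\omega_i,\rho^\vee\rangle
=\sum_{\beta>0,\ w\beta<0}\langle\omega_i,\beta^\vee\rangle .
\end{equation}
If $w<w'$ in $W^P$, then $m_i(w)\le m_i(w')$ for all $i\in I$, with strict
inequality for at least one $i$.

\begin{lem}\label{order}
No Wronskian vanishes identically. If $x\in O^w(t_0)$, then $\Wr_{x,i}$ has
order exactly $m_i(w)$ at $t_0$.
\end{lem}

\begin{proof}
If $\Wr_{x,i}\equiv0$, then $Y_i$ contains the curve $\exp(te)x$ and its
limit for $t\to\infty$. This limit is fixed by $\exp(\C e)$. As $e$ is
regular nilpotent, the only such point is the base point of $Z$, which is
not in $Y_i$.

For $x=wP$ the Wronskian is, for reasons of weight, a multiple of
$t^{m_i(w)}$, and we have just seen that the multiple is non-zero. For
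$x=bwP$ with $b\in N^-$, the vector $bwv_i$ differs from $wv_i$ by weight
vectors of smaller height. These contribute only higher powers of $t$.
\end{proof}

We say that $\bw$ is {\it saturated} if $\sum_km_i(w_k)=c_i$ for every
$i\in I$.

\begin{prop}\label{saturated}
Let $\bw$ be saturated and let $t_1,\dots,t_r\in\PP^1$ be distinct. Then
every $x\in A(\bw,\bt)$ lies in $O^{w_k}(t_k)$ for all $k$, and in $O(t)$
for all other $t$. The divisor of $\Wr_{x,i}$ is $\sum_km_i(w_k)[t_k]$, and
$A(\bw,\bt)$ is finite.
\end{prop}

\begin{proof}
Let $x\in O^{w_k'}(t_k)$, where $w_k'\ge w_k$. By Lemma \ref{order} the form
$\Wr_{x,i}$ has $m_i(w_k')\ge m_i(w_k)$ zeros at $t_k$. It has only $c_i$
zeros in all. Hence equality holds for all $i$ and $k$, so $w_k'=w_k$, and
there are no further zeros. For $t\notin\{t_1,\dots,t_r\}$ it follows that
$A(\bw,\bt)$ is a compact analytic subset of $O(t)\cong\C^d$. By the maximum
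principle it is finite.
\end{proof}

Suppose that $I=\{i\}$ and that $\omega_i$ is minuscule, i.e.,
$\langle\omega_i,\beta^\vee\rangle\le1$ for all roots $\beta$. Then
(\ref{orders}) gives $m_i(w)=\ell(w)$, and likewise $c_i=d$. Thus in the
minuscule case every Schubert problem is saturated.

\section{Reality and transversality}\label{reality}

We first recall what is needed about opers (\cite{DS}, \cite{F}). Let
$\mathfrak l'=[\mathfrak l,\mathfrak l]$ and $e_L=\sum_{j\in J}e_j$. An
{\it oper} for $\mathfrak l'$ on $\PP^1$ is a class of connections
$$
\partial_t-e_L-a(t),\qquad
a\ \text{rational with values in}\ \mathfrak b^-\cap\mathfrak l',
$$
modulo rational gauge transformations with values in $N^-\cap L$. Each class
has a unique canonical form $\partial_t-e_L-\sum q_k(t)p_k$, where the $p_k$
are a real homogeneous basis of the centralizer of a principal nilpotent
element of $\mathfrak n^-\cap\mathfrak l'$. The $q_k$ are differential
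polynomials in $a$ with real coefficients.

\m
Let $\lambda$ be a dominant integral coweight of $\mathfrak l'$. An oper has
{\it type $\lambda$} at $t_0$ if a meromorphic gauge transformation in the
negative Borel subgroup of the adjoint group brings it near $t_0$ to the form
$$
\partial_t-\sum_{j\in J}(t-t_0)^{\langle\alpha_j,\lambda\rangle}e_j-b(t)
$$
with $b$ holomorphic and $\mathfrak b^-\cap\mathfrak l'$-valued. At $\infty$
one uses the coordinate $1/t$. Equivalently, the oper has a regular
singularity with the residue prescribed by $\lambda$ and with trivial local
monodromy. The type is unique, and type $0$ means that the oper is regular.

\m
Now let $x=gP\in Z$ and let $U^-$ be the unipotent radical opposite to $U$.
By Lemma \ref{order} there is a factorization
$$
\exp(te)g=u(t)p(t),\qquad u(t)\in U^-,\quad p(t)\in P,
$$
which is rational in $t$ and regular wherever $x\in O(t)$. The logarithmic
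derivative $p'p^{-1}=\mathrm{Ad}(u^{-1})e-u^{-1}u'$ lies both in
$\mathfrak p$ and in $e+\mathfrak b^-$. Therefore
\begin{equation}\label{levi}
p'p^{-1}=e+a(t),\qquad l'l^{-1}=e_L+a(t),\qquad
a(t)\in\mathfrak b^-\cap\mathfrak l,
\end{equation}
where $l(t)$ is the $L$-component of $p(t)$. The maps $u$ and $a$ depend only
on $x$. Let $D_x$ be the oper given by the $\mathfrak l'$-component of
$\partial_t-e_L-a$.

\m
The oper $D_x$ is determined by its developing map
$t\mapsto l(t)^{-1}(B^-\cap L)\,l(t)$. This subgroup is the image of
$g^{-1}B_tg\cap P$ in $L=P/U$. Hence the construction is
$SL_2$-equivariant. It clearly commutes with complex conjugation, and the
values $q_k(z)$ depend continuously on $x\in O(z)$.

\begin{prop}\label{oper}
\begin{enumerate}
\item If $x\in O^w(t_0)$, then $D_x$ has at $t_0$ the type $\lambda_w$
defined by $\langle\alpha_j,\lambda_w\rangle=\hgt(w\alpha_j)-1$, $j\in J$.
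In particular $D_x$ is regular away from the zeros of the Wronskians.
\item If $D_x=D_y$ and $\Wr_{x,i}$ is proportional to $\Wr_{y,i}$ for all
$i\in I$, then $x=y$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The coweight $\lambda_w$ is dominant because $w\in W^P$. We may assume
that $t_0=0$ and $g\in N^-w$. Lemma \ref{order}, applied to $G^\C/B$, gives
a rational Gauss decomposition
$$
\exp(te)g=n_-(t)h(t)n_+(t)
$$
in which $\omega_j(h)=\delta_j(\exp(te)g)$ has order
$\langle\omega_j-w\omega_j,\rho^\vee\rangle$ at $0$ for every $j\in\Pi$. By
linearity $\alpha_j(h)^{-1}$ has order $\hgt(w\alpha_j)-1$.

The logarithmic derivative $n_+'n_+^{-1}$ lies in $\mathfrak n$ and is
congruent to $\mathrm{Ad}(h^{-1})e$ modulo $\mathfrak b^-$. Hence it equals
$\sum_j\alpha_j(h)^{-1}e_j$. Taking $L$-components, we see that
$\partial_t-l'l^{-1}$ is equivalent under $B^-\cap L$ to
$$
\partial_t-\sum_{j\in J}\alpha_j(h)^{-1}e_j .
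$$
A holomorphic gauge transformation in the adjoint torus removes the unit
factors of the coefficients, and (1) follows.

\m
(2) Denote the data of $y$ by $\tilde u$ and $\tilde a$. For $i\in I$ the
weight $\omega_i$ is a character of $L$ and $\omega_i(l)=\Wr_{x,i}$. Thus
$\omega_i(a)=\Wr_{x,i}'/\Wr_{x,i}$. These characters determine the central
component of $a$, so $a$ and $\tilde a$ have the same central component.
Since $D_x=D_y$, some rational $n(t)\in N^-\cap L$ transforms
$\partial_t-e_L-a$ into $\partial_t-e_L-\tilde a$.

Now $[f_j,e_i]=0$ for $j\in J$ and $i\in I$. Hence $n$ also transforms
$\partial_t-e-a$ into $\partial_t-e-\tilde a$. By (\ref{levi}) the
$N^-$-valued map $\sigma=\tilde u\,n\,u^{-1}$ fixes the connection
$\partial_t-e$. This means that $\sigma(t)=\exp(te)\sigma_0\exp(-te)$ with
$\sigma_0$ constant. Then $\sigma_0$ lies in the unipotent radical of $B_t$
for almost all $t$. Two of these groups are opposite, so $\sigma_0=1$. Thus
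$n=\tilde u^{-1}u\in L\cap U^-=\{1\}$, and
$\exp(te)x=u(t)P=\exp(te)y$.
\end{proof}

\m
Let $\mathfrak m$ be the Langlands dual of $\mathfrak l'$, so that a dominant
integral coweight $\lambda$ of $\mathfrak l'$ is the highest weight of an
irreducible $\mathfrak m$-module $V_\lambda$. We use the following theorem on
the Gaudin model. The operators were constructed in (\cite{FFRe}), their
eigenvalues were related to opers in (\cite{F}), and for self-adjointness
see (\cite{FFRy}). Simplicity and completeness of the spectrum are the main
results of (\cite{R}); see also (\cite{HKRW}). We need only the summand of
$\mathfrak m$-invariants in the space of singular vectors considered there.

\begin{thm}\label{gaudin}
Let $\lambda_1,\dots,\lambda_r$ be dominant integral and let
$\mathcal H=(V_{\lambda_1}\otimes\dots\otimes V_{\lambda_r})^{\mathfrak m}$,
with its standard Hermitian product. For distinct real $t_1,\dots,t_r$ there
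are commuting operators $Q_k(z;\bt)$ on $\mathcal H$, rational in $z$, with
the following properties.
\begin{enumerate}
\item $Q_k(z;\bt)$ is the image of a fixed element of
$U(\zeta^{-1}\mathfrak m[\zeta^{-1}])$ under the evaluation
$\xi\zeta^{-n}\mapsto\sum_a(t_a-z)^{-n}\xi^{(a)}$, where $\xi^{(a)}$ acts on
the $a$-th factor.
\item For real $z$ these operators are self-adjoint.
\item The joint eigenspaces are one-dimensional. The joint eigenvalues
$(q_k(z))$ are exactly the canonical forms of the opers which have type
$\lambda_a$ at $t_a$, $1\le a\le r$, and are regular elsewhere on $\PP^1$.
\end{enumerate}
\end{thm}

A convention which replaces every $V_\lambda$ by its dual would not affect
what follows. If $J=\emptyset$, then $\mathcal H=\C$ and there is just one
oper.

\m
{\it Proof of Theorem \ref{criterion}.} Using $SL_2(\R)$ we may assume that
the zeros $t_1,\dots,t_r$ of the Wronskians are finite. By
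Prop.~\ref{oper}(1), $D_x$ is one of the opers in Thm.~\ref{gaudin}(3). By
self-adjointness its canonical form is real. Hence $D_{\bar x}=D_x$. The
forms $\Wr_{\bar x,i}$ and $\Wr_{x,i}$ have the same zeros and are therefore
proportional. Prop.~\ref{oper}(2) gives $\bar x=x$. \hfill$\square$

\begin{cor}\label{movable}
If $\bw$ is saturated and the $t_k$ are distinct and real, then $A(\bw,\bt)$
is a finite subset of $Z(\R)$. For simply laced $G$ and arbitrary $P$ this
applies to every Levi-movable Schubert problem.
\end{cor}

\begin{proof}
The first statement follows from Prop.~\ref{saturated} and
Thm.~\ref{criterion}. For the second, let $\chi_w$ be the sum of the positive
roots $\beta$ with $w\beta<0$, and let $\chi$ be the sum of the roots of $U$.
By Thm.~15 of (\cite{BK}), rewritten for the opposite cells, a Schubert
problem with non-zero intersection number is Levi-movable if and only if
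$\sum\chi_{w_k}-\chi$ has coefficient zero at $\alpha_i$ for all $i\in I$.
In the simply laced case $\langle\omega_i,\beta^\vee\rangle$ is the
coefficient of $\alpha_i$ in $\beta$. By (\ref{orders}) the condition then
says that $\bw$ is saturated.
\end{proof}

\m
For the rest of this section $I=\{i\}$ and $\omega_i$ is minuscule. We write
$s=s_i$ and $Y=Y_i$, and we omit the index from $\Wr$. The next lemma shows
that solutions do not collide as the real points move.

\begin{lem}\label{collision}
Let $\bw$ be a Schubert problem and let $\bt^\nu$ be a sequence of tuples of
distinct real numbers converging to $\bt\in\R^r$. Assume that either the
entries of $\bt$ are distinct, or $w_2=s$ and $t_1=t_2$ is the only
coincidence. If $x_\nu\ne y_\nu$ are points of $A(\bw,\bt^\nu)$ which
converge to $x$ and $y$, then $x\ne y$.
\end{lem}

\begin{proof}
Let $\mathcal H$ be defined by $\lambda_k=\lambda_{w_k}$. By
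Thm.~\ref{gaudin}(1) the operators $Q_k(z;\bt^\nu)$ converge to operators
$Q_k(z;\bt)$ whenever $z$ is not an entry of $\bt$. We claim that these have
simple joint spectrum.

If the $t_k$ are distinct, this is Thm.~\ref{gaudin}(3). Suppose that
$t_1=t_2$ and $w_2=s$. We have
$\langle\alpha_j,\lambda_s\rangle=-\langle\alpha_j,\alpha_i^\vee\rangle$.
Thus $V_{\lambda_s}$ is the $\mathfrak m$-module generated by the root
vector of $-\alpha_i^\vee$ in the Langlands dual of $\mathfrak g^\C$. Its
weights are roots with the same coefficient at $\alpha_i^\vee$, so its weight
spaces for $\mathfrak m$ are one-dimensional. Consequently
$V_{\lambda_1}\otimes V_{\lambda_s}$ is a sum of pairwise non-isomorphic
modules $V_\lambda$. By Thm.~\ref{gaudin}(1) the limit operators preserve
the decomposition
$$
\mathcal H=\bigoplus_\lambda
(V_\lambda\otimes V_{\lambda_3}\otimes\dots\otimes V_{\lambda_r})^{\mathfrak m}
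$$
and act on the summands as the Gaudin operators for $t_1,t_3,\dots,t_r$. The
spectrum is simple on each summand. Different summands give opers of
different types at $t_1$. This proves the claim.

By Prop.~\ref{saturated} the points $x_\nu$ and $y_\nu$ have the same
Wronskian. By Prop.~\ref{oper} their opers are therefore two different joint
eigenvalues of the $Q_k(z;\bt^\nu)$. The corresponding unit eigenvectors are
orthogonal. After passing to a subsequence they converge to orthonormal joint
eigenvectors of the $Q_k(z;\bt)$.

If $z$ is not an entry of $\bt$, then $\Wr_x(z)$ and $\Wr_y(z)$ are non-zero,
i.e., $x,y\in O(z)$. By continuity the eigenvalues of the two limit vectors
are the canonical forms of $D_x$ and $D_y$. The claim gives $D_x\ne D_y$.
\end{proof}

\begin{prop}\label{transversal}
If $Z$ is minuscule, $\bw$ is a Schubert problem and the $t_k$ are distinct
and real, then $A(\bw,\bt)$ is a transversal intersection.
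\end{prop}

\begin{proof}
We may assume that all $t_k$ are finite and all $w_k\ne1$. Let $\deg(\bw)$
be the intersection number. By Prop.~\ref{saturated} the intersection is
finite and lies in the smooth cells $O^{w_k}(t_k)$. Hence
\begin{equation}\label{bound}
|A(\bw,\bt)|\le\deg(\bw),
\end{equation}
with equality if and only if the intersection is transversal. We prove
equality by induction on $d-r$.

\m
If $r=d$, then all $w_k=s$. By Lemma \ref{order} the Wronskian defines a
morphism $Z\to\PP^d$. The pull-back of a hyperplane is linearly equivalent to
the ample divisor $Y$, so this morphism is finite of degree $\deg(\bw)$. The
sets $A(\bw,\bt)$ are among its fibers. Its general fiber has $\deg(\bw)$
points. Thus $\bt$ is a limit of real tuples $\bt^\nu$ for which equality
holds in (\ref{bound}). Along a subsequence the points of $A(\bw,\bt^\nu)$
converge to points of $A(\bw,\bt)$, and by Lemma \ref{collision} the limits
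are distinct.

\m
If $r<d$, we may assume that $\ell(w_1)\ge2$. Choose $v\in W^P$ which is
covered by $w_1$ in the Bruhat order. Let $S$ be the set of all $w\in W^P$
which cover $v$, and put $\bw'=(w_2,\dots,w_r)$. In the minuscule case all
non-zero coefficients in Chevalley's formula are $1$, so
$$
\deg(v,s,\bw')=\sum_{w\in S}\deg(w,\bw').
$$
By induction, for small real $\varepsilon\ne0$ the problem $(v,s,\bw')$ has
exactly this number of solutions at $(t_1,t_1+\varepsilon,t_2,\dots,t_r)$.
Let $\varepsilon\to0$ along a sequence for which all solutions converge. By
Lemma \ref{collision} the limits are distinct.

Each limit lies in $X^v(t_1)$ and in $X^{w_k}(t_k)$ for $k\ge2$. Its
Wronskian has order exactly $\ell(v)+1$ at $t_1$. By Lemma \ref{order} it
therefore lies in $O^w(t_1)$ for some $w\in S$. Hence
$$
\sum_{w\in S}|A((w,\bw'),\bt)|\ \ge\ \sum_{w\in S}\deg(w,\bw').
$$
By (\ref{bound}) equality holds for every term, in particular for $w=w_1$.
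\end{proof}

\section{Description of the manifolds where the conjecture holds}

From now on $I=\{i\}$ is arbitrary.

\subsection{Lifting Schubert problems}

Non-real solutions will be found in the flag manifold of a subdiagram and
then lifted to $Z$. Let $\Pi'\subset\Pi$ be a connected subdiagram which
contains $i$. Suppose that, as a weight of the corresponding root system
$R'$, $\omega_i$ is a root $\theta$. Being dominant, $\theta$ is the highest
root or the highest short root of $R'$. Let $H$ be its height, and let
$c'_k$, $k\in\Pi'$, be the numbers $c_k$ computed in $R'$.

\begin{prop}\label{lifting}
Suppose that for some $j\in\Pi'$ the root $\alpha_j$ has the same length as
$\theta$ and
$$
(H+1)^2<4c'_j .
$$
Then there is a Schubert problem in $Z$ which, at the points $0,\infty,1$,
has exactly two solutions, both of them non-real.
\end{prop}

\begin{proof}
Let $\mathfrak g'$ be the simple subalgebra defined by $\Pi'$ and let $V'$ be
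the $\mathfrak g'$-module generated by $v_i$. It has highest weight $\theta$,
and its non-zero weights are roots of $R'$. The $e_k$ with $k\notin\Pi'$
annihilate $V'$. Put
$$
e'=\sum_{k\in\Pi'}e_k,\qquad f'=\sum_{k\in\Pi'}c'_kf_k .
$$
For $v\in V'$ let $y(v)$ be the coefficient of $v_i$ in
$\exp(e)v=\exp(e')v$. The functional $y$ factors through the equivariant
projection onto the module generated by $v_i$ under the principal
$\mathfrak{sl}_2$ of $\mathfrak g'$. This module has dimension $2H+1$. The
standard formulas for it show that, for a weight vector $v$ of height $n$,
\begin{equation}\label{sl2}
y(e'v)=(H-n)\,y(v),\qquad y(f'v)=(H+n)\,y(v).
\end{equation}

Choose the shortest $w$ in the Weyl group of $R'$ with $w\theta=\alpha_j$.
Then $w$ and $s_jw$ belong to $W^P$, and $\ell(s_jw)=\ell(w)+1$. Let
$a_0=wv_i$, taken to be real, and let $a_1=f_ja_0$ and
$a_2=\frac12f_j^2a_0$. The Richardson variety
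$X^w\cap\overline{Bs_jwP/P}$ is the rational curve
$$
C=\{[a_0+\tau a_1+\tau^2a_2]:\tau\in\C\}\cup\{[a_2]\}.
$$
The two Schubert varieties belong to $B_0$ and $B_\infty$, and their
codimensions add up to $d-1$. Together with $Y_i(1)$ they form a Schubert
problem. Its solutions are the zeros of $y$ on $C$.

For $k\ne j$ the difference $\alpha_j-\alpha_k$ is not a weight of $V'$.
Hence $f'a_0=c'_ja_1$ and $e'a_2=e_ja_2=a_1$. The vectors $a_0$ and $a_2$
have heights $1$ and $-1$, so (\ref{sl2}) gives
$$
c'_j\,y(a_1)=(H+1)\,y(a_0),\qquad y(a_1)=(H+1)\,y(a_2).
$$
Therefore
$$
y(a_0+\tau a_1+\tau^2a_2)=y(a_2)\bigl(\tau^2+(H+1)\tau+c'_j\bigr).
$$
By Lemma \ref{order}, $y(a_2)\ne0$. So the solutions correspond to the two
roots of this quadratic polynomial, and by assumption they are not real.
\end{proof}

\m
The hypothesis holds for the following marked diagrams $(\Pi',i)$. We use
the numbering and the tables of (\cite{Bo}), where $c'_j$ is twice the sum
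of the coefficients of $\omega_j$ in terms of the simple roots.
$$
\begin{array}{l|c|c|c|c|c}
\Pi' & i & j & H & c'_j & (H+1)^2-4c'_j\\ \hline
B_n,\ n\ge2 & 1 & n   & n    & n(n+1)/2 & 1-n^2\\
C_n,\ n\ge3 & 2 & n-1 & 2n-2 & n^2-1    & 5-4n\\
D_n,\ n\ge4 & 2 & n-2 & 2n-3 & n^2-n-2  & 12-4n\\
E_6 & 2 & 4 & 11 & 42  & -24\\
E_7 & 1 & 4 & 17 & 96  & -60\\
E_8 & 8 & 4 & 29 & 270 & -180\\
F_4 & 4 & 3 & 8  & 30  & -39\\
G_2 & 1 & 1 & 3  & 6   & -8\\
G_2 & 2 & 2 & 5  & 10  & -4
\end{array}
$$

\subsection{Proof of the main theorem}

\begin{thm}\label{main}
Let $P$ be the maximal parabolic subgroup associated to $\omega_i$. The
following are equivalent.
\begin{enumerate}
\item The weight $\omega_i$ is minuscule.
\item For every Schubert problem in $Z$ and all distinct real $t_k$, the
intersection $A(\bw,\bt)$ is transversal and contained in $Z(\R)$.
\item Every Schubert problem with three conditions, posed at $0,\infty,1$,
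has only real solutions.
\end{enumerate}
\end{thm}

\begin{proof}
If $\omega_i$ is minuscule, then every Schubert problem is saturated, and (2)
follows from Cor.~\ref{movable} and Prop.~\ref{transversal}. Clearly (2)
implies (3).

\m
Suppose that $\omega_i$ is not minuscule. By Prop.~\ref{lifting} it is enough
to find in $(\Pi,i)$ one of the marked diagrams of the table. We write
$(\Pi',k)$ for a subdiagram in which the node $i$ has the number $k$. In
type $A$ all fundamental weights are minuscule. The other cases are as
follows.
\begin{itemize}
\item $B_n$, $i<n$: the nodes $i,\dots,n$ form $(B_{n-i+1},1)$.
\item $C_n$, $2\le i<n$: the nodes $i-1,\dots,n$ form $(C_{n-i+2},2)$. For
$i=n$ the nodes $n,n-1$ form $(B_2,1)$.
\item $D_n$, $2\le i\le n-2$: the nodes $i-1,\dots,n$ form $(D_{n-i+2},2)$.
\item $E_n$, $4\le i<n$: the nodes $2,\dots,i+1$ form $(D_i,2)$. For $i=3$
the nodes $1,\dots,5$ form $(D_5,2)$. For $i=2$ we use $(E_6,2)$. For $i=1$
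and $n\ge7$ we use $(E_7,1)$, and $(E_8,8)$ is in the table.
\item $F_4$: for $i=1,2,3$ we use $(B_3,1)$, $(B_2,1)$ and $(C_3,2)$,
respectively. The case $i=4$ and both cases for $G_2$ are in the table.
\end{itemize}
The nodes which have been omitted are $(B_n,n)$, $(C_n,1)$, $(D_n,1)$,
$(D_n,n-1)$, $(D_n,n)$, $(E_6,1)$, $(E_6,6)$ and $(E_7,7)$. These are exactly
the minuscule ones outside type $A$. Thus (3) implies (1).
\end{proof}

\m
For example, in the Cayley plane $E_6/P_1$ any $16$ distinct real osculating
Schubert divisors meet in $78$ distinct real points. In the Freudenthal
variety $E_7/P_7$ any $27$ of them meet in $13110$ distinct real points.
These numbers are the degrees of the two varieties.

\m
Thm.~\ref{criterion} and Cor.~\ref{movable} hold for all parabolic subgroups,
but the induction in Prop.~\ref{transversal} uses that every Schubert problem
is saturated. We do not claim transversality for saturated problems outside
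the minuscule case, and the classification in Thm.~\ref{main} concerns
maximal $P$ only.

\end{document}
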